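# Critical exponents of the high-dimensional antiferromagnetic three-state Potts model using a convergent sequence of mean-field approximations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The nearest-neighbour antiferromagnetic three-state Potts model on $\mathbb Z^d$ is treated rigorously for every sufficiently large finite $d$. Its transition is proved to be continuous, with $\alpha=0$, $\beta=1/2$, $\gamma=1$, $\delta=3$ and an $O(2)$-invariant critical equation of state. This is the behaviour of the XY class above four dimensions. Just below the critical temperature, a sixth-order anisotropy is proved to select broken-sublattice-symmetry order. The case $d=3$ is not covered.

## 1. Introduction

The three-state Potts antiferromagnet on a hypercubic lattice has only a discrete symmetry, yet it is expected to acquire a continuous one at its critical point. So far this expectation has rested on approximations and simulations.

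Banavar et al. [1] proposed the XY universality class, whereas Ueno et al. [2] reported different exponents for $d=3$. Cluster simulations [3] favoured the XY values. Kolesik and Suzuki [4] applied the coherent-anomaly method to three mean-field approximants and obtained $\alpha=-0.011$, $\beta=0.351$, $\gamma=1.309$ and $\delta=4.73$. They could neither bound the error nor decide the type of ordering. The XY exponents are now known very accurately [5], but applying them to the Potts model presupposes universality. Several intermediate ordered phases have also been proposed [6]. Renormalization-group arguments [7] favour a single phase with broken sublattice symmetry (BSS).

Rigorous work has established BSS order for large $d$, at zero temperature [8] and at low temperature [9]. The uniqueness threshold has been analysed on trees [10]. For ferromagnets, high-dimensional exponents follow from correlation inequalities [11, 12] which are unavailable here. To our knowledge, there was no $d$ for which the antiferromagnet had been proved to have a continuous transition at positive temperature, or for which any of the four exponents had been proved to exist.

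We prove continuity, determine all four exponents and the critical equation of state, and identify the ordering near the transition. The Hamiltonian is that of [4], but the dimension must be large. We obtain no new estimates for $d=3$.

Like [4], we use a sequence of mean-field approximants. Ours retain the fluctuations of the last $n$ steps of a dynamics, and we prove that they converge. The construction draws on the projection method, on gradient representations of correlations, and on inductive forms of the lace expansion [13]. The final step uses chessboard estimates in a way close to recent work on the hard-core model [14].

Section 2 constructs the approximants. Section 3 states and proves the theorem on critical behaviour. Section 4 contains concluding remarks.

## 2. Mean-field approximants based on the heat-bath dynamics

Represent the Potts states by cube roots of unity $s_x$. Put $\sigma_x=(-1)^{x_1+\dots+x_d}s_x$ and $u\cdot v=\mathrm{Re}\,u\bar v$. At temperature $T$, the Hamiltonian $\sum_{\langle xy\rangle}\delta(s_x,s_y)$ with a staggered field $h\in\mathbb C$ gives the weight
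$$\exp\Big(\frac Kd\sum_{\langle xy\rangle}\sigma_x\cdot\sigma_y+2\sum_xh\cdot\sigma_x\Big),\qquad K=\frac{2d}{3T}.\tag1$$
Let $D$ be the simple random walk kernel. Given its neighbours, a spin of parity $t$ has mean $F_t(KD\sigma+h)$, where
$$F_t(\phi)=\phi+\tfrac12(-1)^t\bar\phi^2-\tfrac12|\phi|^2\phi+O(|\phi|^4).\tag2$$
The law of a spin is determined by its mean, which lies in a triangle.

**Runs.** A *run* is a Markov chain $\sigma(0),\dots,\sigma(n)$ started from a product law. All spins of $\sigma(t)$ take the three values of parity $t$, and either starting parity is allowed. Given the past, they are independent with means
$$\Phi_{t,x}=F_t\big(K(D\sigma(t-1))_x+h\big)+b_x(t).$$
The $b_x(t)$ are deterministic *controls*. For $b=0$, the sites of parity $t$ at time $t$ perform the alternating heat-bath dynamics of (1). Write $m(t)=E\sigma(t)$ and
$$\Gamma(t)=\|m(t)-Dm(t-1)\|_\infty+\big\|(D|m(t)|^2-|Dm(t)|^2)^{1/2}\big\|_\infty .$$
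For a small constant $\eta$, a run of length $n$ is *admissible* if
$$K\in I_n,\qquad |h|\le\eta n^{-3/2},\qquad\|b(t)\|_\infty\le\eta t^{-3/2}.$$
The intervals $[1-\eta,1+\eta]=I_1\supset I_2\supset\cdots$ are defined in (9). A segment of an admissible run, conditioned on its initial state, is admissible.

**A Jacobian for discrete spins.** A function $G$ is affine in each $\sigma_y$, with slope $\nabla_yG$. Set
$$|G|_k=\sum_{i\le k}\ \sum_{y_1,\dots,y_i}\sup|\nabla_{y_1}\cdots\nabla_{y_i}G|.$$
Differences are averages of derivatives. Hence the product and chain rules, applied to multi-affine extensions, control products, smooth compositions and one-step expectations in these norms, uniformly in $d$. Let $P_{i,t}$ denote the transition operators, and $P$ a single step.

Consider a step $\sigma\to\sigma'$. Let $\sigma^\theta$ be $\sigma$ with $\sigma_y$ moved a fraction $\theta$ of the way to another spin value $e$. Let $L^\theta$ be the resulting likelihood ratio for $\sigma'$. The two choices of $e$ define a real $2\times2$ matrix $\hat A_t(z,y)$ by
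$$\hat A_t(z,y)(e-\sigma_y)=K\int_0^1L^\theta\,F_t'\big(K(D\sigma^\theta)_z+h\big)(e-\sigma_y)\,d\theta .$$
With $A_t(z,y)=D(z-y)\hat A_t(z,y)$, integration in $\theta$ gives
$$\nabla_yPG=E\Big[\sum_z\nabla_zG(\sigma')A_t(z,y)\,\Big|\,\sigma\Big].\tag3$$
The function $\log L^\theta$ is a sum over the $2d$ neighbours $z'$ of $y$. Each term is $1/d$ times a smooth function of $(D\sigma)_{z'}$ and $\sigma'_{z'}$. Thus $|\hat A_t(z,y)|_k\le C_k$, and $L^\theta$ has conditional variance $O(1/d)$.

Put $J_{t,i}=A_t\cdots A_{i+1}$ and $U_{t,i}=E[J_{t,i}\mid\sigma(i)]$, so that $U_{t,i}(x,y)=\nabla_yP_{i,t}\sigma_x$. For fixed $K$, let $j_n(x)$ be the supremum of $\|J_{n,0}(x,0)\|_{L^{100}}$ over admissible runs of length $n$. The Markov property gives
$$j_{n+l}\le j_n*j_l,\qquad j_n\le C^nD^n .$$
A function $f$ of *grade* $n$ is one supported where $D^n>0$, with the norm
$$\|f\|_n=\Big(\sum_x|f(x)|^2/D^n(x)\Big)^{1/2}.$$
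By Cauchy–Schwarz, $\|f*g\|_{n+l}\le\|f\|_n\|g\|_l$ and $\|f\|_{\ell^1}\le\|f\|_n$. Also $\|f\|_{\ell^2}\le(\max D^n)^{1/2}\|f\|_n$. Finally, set $W(n)=(1+n/d)^d$.

**Proposition.** There are constants $B,B',\eta,\kappa,B''$ such that, for large $d$, all admissible runs of any length $n\ge1$ satisfy
$$\|m(n)\|_\infty\le Bn^{-1/2},\qquad\Gamma(n)\le B'/n,\qquad\|j_n\|_n\le B''W(n)^\kappa .\tag4$$

The proof occupies the rest of this section. The constants are chosen in the order listed, and $d$ is chosen last. Assume (4) for $n<N$, and consider runs of length at most $N$. The bound on $j_n$ then holds for $n=N$ up to a constant factor.

In this section $o(1)$ refers to $d\to\infty$, uniformly in $N$. A bound is *mild* if it is $CW(n)^{C\kappa}$, and *rapid* if it is $CW(n)^{-c}$. The constants in these exponents are absolute, and the prefactors are independent of $d$ and $N$. Powers of $n$ are mild. For small $\kappa$, each product of a mild and a rapid bound occurring below is rapid.

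We write $\varepsilon_n$ for any bound $o(1)W(n)^{-c}$. A rapid sequence which is $o(1)$ for each fixed $n$ has this form.

**Lemma 1.**

(a) $\max D^n$ is rapid.

(b) If $0\le f\le C^nD^n$ and $g\ge0$ has grade $a$, then
$$\|(f^2*g^2)^{1/2}\|_{n+a}\le Cn\,W(a\wedge n)^{-c}(1+\|f\|_n)\|g\|_a .$$

(c) If $f$ has grade $l$ and sum zero, then $\|f*D^k\|_{l+k}\le(l/(l+k))^{1/2}\|f\|_l$. If $f$ also has the lattice symmetries, the exponent $1/2$ improves to $1$.

*Proof.* (a) We have $\max D^n\le D^{2\lfloor n/2\rfloor}(0)$. The sequence $D^{2k}(0)$ decreases, so it is at most a constant times the continuous-time return probability at time $k$. That probability factorizes over coordinates and is at most $(1+k/d)^{-cd}$.

(b) The square of the left side is
$$\sum_{u,v}\frac{f(v)^2}{D^n(v)}\,\frac{g(u)^2}{D^a(u)}\,\pi(u,v).$$
Here $\pi$ is the probability that the last $n$ of $n+a$ steps sum to $v$, given that all of them sum to $u+v$. We may assume that $n$ is large.

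Let $R=\lceil\vartheta(n\wedge d)\rceil$ with $\vartheta$ small. Call $n$ steps *diverse* if no $R$ of the $2d$ directions carry more than half of them. The opposite has probability at most
$$\tbinom{2d}R2^n(R/2d)^{n/2}\le(2e)^n\vartheta^{n/4}.$$
For small $\vartheta$, those $v$ for which diversity has conditional probability below $1/2$ therefore contribute at most $2e^{-n}\|g\|_a^2$. For every other $v$, we may insert diversity into the event defining $\pi$ at the cost of a factor $2$.

Condition on the total number of steps in each direction. The counts $k_e$ among the last $n$ steps are independent binomials of parameter $\theta=n/(n+a)$, conditioned on $\sum k_e=n$. That event has probability at least $c/\sqrt n$.

A binomial gives the value $k$ probability at most $(1+(1-\theta)k)^{-c}$. Indeed, this probability is at most $\max(\theta^k,1/2)$, and for large $(1-\theta)k$ the Stirling and Chernoff bounds apply. Diversity and concavity of the logarithm give
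$$\prod_e(1+(1-\theta)k_e)\ge\Big(1+\frac{a\wedge n}{4R}\Big)^R\ge W(a\wedge n)^c .$$
Either the positive or the negative directions supply the square root of this product. Given the counts of one sign, $v$ determines those of the other. This proves (b).

(c) The ratio $f*D^k/D^{l+k}$ is a conditional expectation of $f/D^l$, symmetrized over the $l+k$ steps. Symmetrization multiplies the squared norm of the Hoeffding component of order $i$ by $\binom li/\binom{l+k}i\le(l/(l+k))^i$. The component of order $0$ vanishes. With lattice symmetry, so does that of order $1$. ∎

**Lemma 2.** Let $n=t-i$. There are kernels $g_n$ of grade $n$ and mild norm with the following properties.

(a) If $k\le99$ and $|\nabla_zG|_k\le f(z)$ for all $z$, then $|\nabla_yP_{i,t}G|_k\le(f*g_n)(y)$.

(b) Consider derivatives of order at most $90$ in $(m(0),b,h,K)$, along directions of sup norm at most $1$. Those of $EG(\sigma(t))$ are bounded by $|G|_{100}$, and those of $EU_{t,i}(x,y)$ by $g_n(x-y)$, up to factors mild in $t$.

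(c) $\sup|\nabla_vU_{t,i}(x,z)|$ is bounded by a sum of $O(n)$ terms
$$\sum_uf(x-u)f'(u-z)f''(u-v).\tag5$$
In each term, for some $0\le l\le n$, the kernels $f\le C^{n-l}D^{n-l}$ and $f'$ have grades $n-l$ and $l$ and mild norms. As functions of $l$, $\|f''\|_{\ell^1}$ is mild and $\|f''\|_{\ell^2}$ is rapid.

*Proof.* For $G(\sigma')$ and $H(\sigma,\sigma')$, (3) and the discrete product rule give
$$\nabla_yE[GH\mid\sigma]=\sum_zE[\nabla_zG\,HA(z,y)\mid\sigma]+r_y,\qquad\sum_y|r_y|_{k-1}\le C|G|_{k-1}|H|_k .$$
The bound holds because, in every term of $r_y$, the difference falls on $H$ and $G$ has at most one spin frozen. Induction on $k$ now yields
$$\nabla_{y_0}\cdots\nabla_{y_k}PG=E\Big[\sum_{z_0,\dots,z_k}\nabla_{z_0}\cdots\nabla_{z_k}G\prod_sA(z_s,y_s)\,\Big|\,\sigma\Big]+r,$$
where $\sum_{y_1,\dots,y_k}\sup|r|\le C\sum_zD(z-y_0)|\nabla_zG|_{k-1}$.

Iterate this identity in time. The top-order term is propagated by $k+1$ copies of $J$, which Hölder's inequality bounds by copies of $j$. Thus $f_k^n(y)=|\nabla_yP_{t-n,t}G|_k$ satisfies
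$$f_k^n\le f_{k-1}^n+(\text{mild})\Big(j_n*f+\sum_{l<n}j_l*D*f_{k-1}^{n-l-1}\Big),$$
with $f_0^n\le j_n*f$. This proves (a).

For a parameter derivative, $\partial(PG)=\sum_zP(\nabla_zG)\,\partial\Phi_z$. Each derivative therefore costs one order of smoothness and preserves the grading. Distributing the derivatives among the steps and applying (a) between them gives (b).

For $k=1$, the dependence of $\hat A$ on the spins gives
$$|r|\le C\sum_z\sup|\nabla_zG|\,D(z-y_0)\big[\delta_{y_0y_1}+D^2(y_0-y_1)+D(z-y_1)\big].$$
Propagating this remainder with two copies of $j$ gives (5), with $u=y_0$ or $u=z$. ∎

Expose the steps of a run one at a time and apply the bounded-differences inequality to each. With $o_v=\sup|\nabla_vG|$, this gives
$$\|G-EG\|_{L^{100}}\le C\sum_{l\ge0}\|j_l*o\|_{\ell^2}\le C\|o\|_{\ell^2}^{0.9}\|o\|_{\ell^1}^{0.1}.\tag6$$
The last step interpolates between $\|j_l\|_{\ell^1}\|o\|_{\ell^2}$ and $\|j_l\|_{\ell^2}\|o\|_{\ell^1}$. In particular,
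$$\mathrm{Var}(D\sigma)_x\le Cd^{-0.9},\qquad\hat A_t(z,y)=KF_t'\big(K(Dm(t-1))_z+h\big)+o(1)\ \text{ in }L^{100}.\tag7$$

**Arrays.** An *array* is a family of random fields $w:\mathbb Z^d\to\mathbb C$. Its envelope is $f(x)=\sup\|w_x\|_{L^{100}}$, the supremum being over the family. Its norm is either $\sup f$ or, in grade $a$, $\|f\|_a$. Each time step raises the grade by one.

The run and its inputs may be chosen at random beforehand, and differently for each member of the family. The symbol $E$ averages over the run only, while $L^{100}$ includes all randomness. Operator norms are taken over all such choices, both in the sup norm and in all grades with $W(a)^2\ge W(n)$, where $n$ is the length of the run. Since the choice may depend on the output site, suprema over operators may be taken pointwise. For a convolution, the operator norm is at most the graded norm of its kernel.

**Lemma 3.** Let $w(i)=A_iw(i-1)+v(i)$, with $w(0)=v(0)$ and with sources $v(i)$ fixed before the run. Put $u(i)=Ew(i)$. Then
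$$\|w(t)-u(t)\|\le\sum_{n\ge1}\varepsilon_n\|u(t-n)\|.$$

*Proof.* Telescoping gives
$$w(t)=\sum_i(U_{t,i}A_i-U_{t,i-1})w(i-1)+\sum_iU_{t,i}v(i).$$
The first sum consists of martingale differences. Consider the $x$ component of a term of either sum as a function of $\sigma(i)$. Let $n=t-i$, and call its input $w$.

By Lemma 2(c), its oscillations $o$ are bounded by $O(n+1)$ functions $f''*Q$, where
$$Q(u)=f(x-u)\,(f'*|w|)(u).$$
The dependence of $A_i$ on $\sigma(i)$ contributes one such function, with $f=j_n*D$, $f'=\delta$ and $f''=D$. Consequently $\|o\|_{\ell^1}$, as an array in $x$, has norm at most a mild multiple of $\|w\|$.

For $\|o\|_{\ell^2}$ the multiple is rapid. If $l\ge n/2$, use $\|f''\|_{\ell^2}\|Q\|_{\ell^1}$. If $l<n/2$, use $\|f''\|_{\ell^1}\|Q\|_{\ell^2}$. Minkowski's inequality replaces $|w|$ by its envelope, and then Lemma 1(a) applies in the sup norm and Lemma 1(b) in the graded norm.

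Bounded differences and (6) thus give rapid bounds for all centred terms. For fixed $n$ these terms are $o(1)\|w\|$ by (7). Since $\|v(i)\|\le\|w(i)\|+C\|w(i-1)\|$, we obtain
$$\|w(t)-u(t)\|\le\sum_{n\ge1}\varepsilon_n\|w(t-n)\|.$$
Iterate this inequality, using $W(n+l)\le W(n)W(l)$. ∎

**The approximants.** Prescribe $m(t-n),\dots,m(t-1)$. Start a run at time $t-n$ from the product law with means $m(t-n)$, and choose the controls successively to produce the other prescribed means. Define
$$\mathcal K_n(m)=E\,F_t(KD\sigma(t-1)+h),\qquad\mathcal K_0(m)=F_t(KDm(t-1)+h),$$
and $\Delta_n=\mathcal K_n-\mathcal K_{n-1}$. Thus $\mathcal K_0$ is ordinary mean-field theory, while every run satisfies $m(t)=\mathcal K_t(m)+b(t)$ exactly.

By (3), a variation $v$ of the controls changes $EG(\sigma(t))$ by $E[\nabla G\cdot w(t)]$. Let $\rho_{t,l}=\partial\mathcal K_n/\partial m(t-l)$. Apply Lemma 3 with $u$ vanishing at all times before $t$ except $t-l$. Together with (7), this gives
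$$\|\rho_{t,l}-\partial\mathcal K_0/\partial m(t-l)\|\le\varepsilon_l .\tag8$$
Moreover $\mathsf U=(EU_{t,i})$, viewed as a triangular matrix in time, equals $(1-\rho)^{-1}$.

**Lemma 4.** On the domain $\|m\|_\infty,|h|\le\eta n^{-3/2}/5$, $K\in I_n$, the following hold.

(a) The derivatives of $\Delta_n$ of order at most $8$ in $(m,h,K)$ have sup norm at most $d^{-2/3}\varepsilon_n$.

(b) The operators $\partial\Delta_n/\partial m(t-l)$ have norm at most $\varepsilon_n$. So do their first two derivatives in $(m,h)$ along directions of sup norm at most $1$.

The bounds on $\Delta_n$ in (a) and on $\partial\Delta_n/\partial m(t-l)$ in (b) also hold at the means of every admissible run. Part (a) remains true when the final observable $F_t$ is replaced by any fixed smooth function of $((D\sigma)_x,K,h)$.

*Proof.* We first shorten an admissible run of length $n$ by one step. Let $\xi=\Phi_1-m(1)$. For $0\le\theta\le1$, give $\sigma(1)$ the conditional means $m(1)+\theta\xi$, and adjust the controls to keep all later means fixed. At $\theta=0$ this is a run started at time $1$ from a product law.

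The $\theta$-derivative corresponds to $w(1)=\xi$ and $Ew(i)=0$. In (6), the extra random layer $\sigma(0)$ only adds a convolution with $CD$. The proof of Lemma 3 has one new term, $U_{i,1}\xi$. Its direct dependence on $\sigma(0)$ is bounded by $Cj_{i-1}*D$, whose $\ell^2$ norm is rapid, and $\|\xi\|=o(1)$. Hence, in the sup norm,
$$\|w(i)\|+\|\partial_\theta b(i)\|\le\varepsilon_i .$$
Since $\eta i^{-3/2}+\varepsilon_i\le\eta(i-1)^{-3/2}$, induction on $i$ shows that the run from time $1$ stays admissible for all $\theta$. This justifies the estimates and allows repeated shortening.

It follows that $\Delta_n$ is rapid. By (7) it is also $O(d^{-0.9})$, so it is at most $d^{-0.8}\varepsilon_n$.

For $l>n/2$, (8) bounds $\partial\Delta_n/\partial m(t-l)$. For $l\le n/2$, use
$$\partial_\theta\rho=(1-\rho)(\partial_\theta\mathsf U)(1-\rho)$$
on the last $l$ steps. There $w$ and $\partial_\theta b$ are at most $\varepsilon_n$, so Lemma 2 gives the same bound for $\partial_\theta\mathsf U$.

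Next, the Jacobian of the map from means to controls is $1-\rho$, which is bounded. Lemma 2(b) and differentiation of the inverse map show that $\mathcal K_n$ and $\rho=1-\mathsf U^{-1}$ have mild derivatives up to order $90$. On a convex domain of size $r$, the Landau–Kolmogorov inequality gives
$$\|f^{(k)}\|_\infty\le Cr^{-k}\|f\|_\infty+C\|f\|_\infty^{1-k/90}\|f^{(90)}\|_\infty^{k/90}.$$
Apply it at each site, in the span of the directions concerned. This gives (a), and with Hölder's inequality it gives (b).

It remains to check that the stated domain produces admissible runs. By symmetry, $\mathcal K_i$ vanishes at $m=h=0$. Part (a) for $i<n$ gives $\|\mathcal K_i\|_\infty\le2(\|m\|_\infty+|h|)$. Thus $b(i)=m(i)-\mathcal K_i$ has norm at most $\eta n^{-3/2}$, and induction on $n$ completes the proof. ∎

The Taylor coefficients at $m=h=0$ respect the lattice symmetries, conjugation, rotation by $2\pi/3$, and the sign change combined with a unit time shift. The linear coefficients are therefore real symmetric convolution kernels. Let $\lambda_n(K)$ be their total mass in $\mathcal K_n$, and define
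$$I_{n+1}=\{K\in I_n:\lambda_n(K)\le1+1/(n+1)\}.\tag9$$
This is an interval containing $[1-\eta,1-\eta/2]$, since $\lambda_n=K+o(1)$ and $\lambda_n'=1+o(1)$.

Fix $K\in I_N$. Let $\boldsymbol\rho=(\rho_l)_{l\ge1}$ be the linear part of $\mathcal K_{N-1}$, acting by $(\boldsymbol\rho X)(t)=\sum_l\rho_l*X(t-l)$. Let $\hat\rho_l$ be the mass of $\rho_l$, and put
$$\lambda=\sum\hat\rho_l\le1+1/N,\qquad\lambda_-=\sum(-1)^l\hat\rho_l .$$
By the symmetries, the second derivative in $m$, evaluated on a constant $v$ and an arbitrary $X$, is $(-1)^t\bar v\,(\mathbf q\bar X)(t)$. The kernels $\mathbf q=(q_l)$ are real and symmetric, with total mass $q=K^2+o(1)$.

Put $\rho_l'=\rho_l-\hat\rho_lD^l$, and define $q_l'$ in the same way. Then
$$\|\rho_l'D^k\|+\|q_l'D^k\|\le\varepsilon_l/(k+1).\tag{10}$$
To see this, treat each $\Delta_n$ separately. For $k<n$, use Lemma 4(b). For $k\ge n$, apply Lemma 4(b) to the array $D^n$ and then use Lemma 1(c).

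**Lemma 5.** For $t\le N$, the coefficients $R_t$ of $(1-\boldsymbol\rho)^{-1}$ satisfy
$$\|R_t-\lambda^tD^t\|=o(1),\qquad\|R_t-DR_{t-1}\|\le C\frac{\log(t+2)}{t+1}.$$
If $\|fD^k\|\le(k+1)^{-\theta}$ for all $k$, with $\theta\in\{\frac12,1\}$, then $\|fR_t\|\le C(t+1)^{-\theta}$.

*Proof.* Write $1-\sum\hat\rho_lz^l=1-\lambda z+(1-z)e(z)$, where the coefficients of $e$ are at most $\varepsilon_l$. Use the algebra norm $\sum_{n\le N}|x_n|+\max_{n\le N}n|x_n|$. In this norm $(1-z)/(1-\lambda z)$ is bounded and $e$ is $o(1)$. A Neumann series shows that $r=(1-\sum\hat\rho_lz^l)^{-1}$ has coefficients
$$r_n=\lambda^n+o(1),\qquad|r_n-r_{n-1}|\le C/n .$$

With $\mathbf r=(r_nD^n)$, expand $(1-\boldsymbol\rho)^{-1}=\mathbf r\sum_{i\ge0}(\mathbf r\boldsymbol\rho')^i$. For $i\ge1$, the coefficients of $z^k$ in $r^i$ and $r^{i+1}$ are at most $C^i(1+k/i)^{i-1}$ and $C^i(1+k/i)^i$. Sharing $D^k$ equally among the factors in (10) gives
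$$\|\rho'_{l_1}\cdots\rho'_{l_i}D^k\|\le2^i(1+k/i)^{-i}\prod_s\varepsilon_{l_s}.$$
Summation proves the first bound.

Now $t+1=k+1+\sum l_s\le(k+1)\prod(1+l_s)$. Hence $\sum_i(\mathbf r\boldsymbol\rho')^i$ has coefficients $O(1/(t+1))$. Convolution with $(r_n-r_{n-1})D^n$ gives the second bound. For the third, assign half of $D^k$ to $f$. ∎

We now prove (4) for $n=N$.

**Normal form.** Put $\mu(t)=Dm(t-1)$ and $\nu_t=\min(t^{-1/2},\sqrt d/t)$. A neighbouring value differs from the local average by at most $\sqrt{2d}\,\Gamma$. Summing along a path gives, whenever $D^l(x-y)>0$,
$$|m_y(t-l)-\mu_x(t)|+|\mu_y(t-l)-\mu_x(t)|\le C(B,B')\,l\nu_t .\tag{11}$$

In $m(t)=\mathcal K_t+b(t)$, the terms $\Delta_n$ with $n>t^{1/4}$ total $o(1)t^{-10}$. The others can be Taylor expanded by Lemma 4, except for bounded $t$, when they are $o(1)$ anyway. In their quadratic parts, (11) allows us to replace $m$ by $\mu_x(t)$ with error $o(1)t^{-3/2}$, because $d^{-2/3}\sqrt d\to0$. Thus
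$$m(t)=(\boldsymbol\rho m)(t)+\tfrac q2(-1)^t\bar\mu^2-\tfrac12|\mu|^2\mu+O\big((\eta+o(1))t^{-3/2}+t^{-2}\big).\tag{12}$$
Here, and until we turn to $j_N$, implied constants depend only on $B$.

In the same way, $(\boldsymbol\rho m)(t)=\lambda\mu+o(1)/t$. Also, $\boldsymbol\rho$ maps the sequence $(-1)^t\bar m(t)^2$ to
$$(-1)^t\lambda_-\bar\mu^2+O(\Gamma(t-1)^2)+o(1)t^{-3/2}.$$
Define
$$X(t)=m(t)-c_*(-1)^t\bar m(t)^2,\qquad c_*=\frac q{2(\lambda^2-\lambda_-)}=\tfrac14+O(\eta).$$
The quadratic terms cancel in $Y=(1-\boldsymbol\rho)X$, and the cubic coefficient is $-\frac12-c_*\lambda q$. Therefore
$$Y(t)=-\tfrac34|DX(t-1)|^2DX(t-1)+O\big((\eta+o(1))t^{-3/2}+t^{-2}+\Gamma(t-1)^2\big).\tag{13}$$
Cutting $X$ off before a time $t_1\ge t/2$ gives
$$X(t)=R_{t-t_1}X(t_1)+\sum_{t_1<i\le t}R_{t-i}\big(Y(i)+Y'(i)\big).\tag{14}$$
The terms $Y'(i)$ contain the memory of times before $t_1$, and $\|Y'(i)\|_\infty\le o(1)t^{-1/2}(i-t_1)^{-2}$.

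**The bound on $\Gamma$.** Since $\Gamma(i)\le Ci^{-1/2}$, (13) gives $\|Y(i)\|_\infty\le C(1+B')i^{-3/2}$. The spatial part of $\Gamma$ is the supremum of $\|f*m\|_\infty$ over kernels $f$ of grade $1$, sum zero and norm $1$. Apply Lemmas 1(c) and 5 to (14), with $t_1=N-\lfloor\vartheta N\rfloor$. This yields
$$\Gamma(N)\le C\big(\vartheta^{-1/2}+\vartheta^{1/2}(1+B')\big)/N .$$
Choose $\vartheta$ small and then $B'$ large. A large $B'$ also covers bounded $N$.

**The bound on $m$.** Consider first the mean-field recursion with $K\le1$ and $h=b=0$. Write a single-spin law as $(1+x_s)/3$, let $\langle\cdot\rangle$ average over the three states, and put $\mathcal L=\langle x\log(1+x)\rangle$. This function is convex and vanishes at $0$. Averaging over neighbours and multiplying by $K$ therefore do not increase its supremum over sites.

The remaining operation is $1+x'=e^{-x}/\langle e^{-x}\rangle$. Since $x(1-e^{-x})\le x\log(1+x)$,
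$$\mathcal L'=\frac{\langle x(1-e^{-x})\rangle}{\langle e^{-x}\rangle}\le\frac{\mathcal L}{1+c\mathcal L}.$$
So this recursion satisfies $\|m(t)\|_\infty\le B_0t^{-1/2}$ with $B_0$ absolute. Take $B=B_0+3$. For any fixed $t_0$, continuity and (7) give the required bound for $N\le t_0$, provided $\eta$ is small.

For $N>t_0$, take $t_1=\lceil N/2\rceil$ in (14) and replace $R_i$ by $\lambda^iD^i$. Compare $X$ with the solution of
$$v(i+1)=\big(\lambda-\tfrac34|Dv(i)|^2\big)Dv(i),\qquad v(t_1)=X(t_1).$$
The cubic term has Lipschitz constant $O(1/N)$, so Gronwall's inequality gives
$$\|X(N)-v(N)\|_\infty\le C(\eta+o(1))N^{-1/2}+C(1+B'^2)/N .$$
Moreover $\|v(i+1)\|_\infty^{-2}\ge\lambda^{-2}\|v(i)\|_\infty^{-2}+1$. As $\lambda\le1+1/N$, this implies $\|v(N)\|_\infty\le2.4N^{-1/2}$. Taking $t_0$ large and then $\eta$ small gives $\|m(N)\|_\infty\le3N^{-1/2}$.

**The bound on $j_N$.** Let $a$ be the least integer with $W(a)^2\ge W(N)$. Condition on the first $a$ steps and restart the clock. The initial array $u(0)=J_{a,0}(\cdot,0)$ has grade $a$ and norm at most $\|j_a\|_a$. Its conditional mean evolves by $u(t)=\sum_l\rho_{t,l}u(t-l)$. By Lemma 4(b) and (11),
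$$u(t)=(\boldsymbol\rho u)(t)+(-1)^t\bar\mu(t)(\mathbf q\bar u)(t)+O\big(\nu_t\max_{i<t}\|u(i)\|\big).$$

Fix a large constant $t_2$, and define a new sequence $X$ by
$$u=X+\frac q{1-\lambda_-}Z,\qquad Z(t)=(-1)^t\bar\mu(t)\bar X(t)\mathbf 1_{t\ge t_2}.$$
Set
$$y_t=\|((1-\boldsymbol\rho)X)(t)\|,\qquad S_t=\sum_{i\le t}y_i,\qquad V_t=\sum_{i\le t}y_i(t-i+1)^{-3/4}.$$
Lemma 5 and (10) give $\|X(t)\|\le CS_t$ and $\|(\mathbf qX)(t)-qX(t)\|\le CV_t$. The second estimate also holds for the kernels $((-1)^l\rho_l)$, whose mass is $\lambda_-$. With (11), it follows for $t\ge2t_2$ that
$$\|(\boldsymbol\rho Z)(t)-\lambda_-Z(t)\|\le C\nu_tS_t+Ct^{-1/2}V_t .$$

The alternating terms therefore cancel, leaving $y_t\le C\nu_tS_t+Ct^{-1/2}V_t$. When this is summed over $2t_2\le t\le n$, the last term contributes at most $Ct_2^{-1/4}S_n$ and can be absorbed. Gronwall's inequality and Lemma 3 give
$$\|j_N\|_N\le C\exp\Big(C\sum_{t\le N}\nu_t\Big)\|j_a\|_a ,$$
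with $C$ independent of $B''$.

Now $\nu_t=\min(1,d/t)/\sqrt{t\wedge d}$, whereas $\log W(N)\ge\frac12\sum_{t\le N}\min(1,d/t)$. For large $d$ the prefactor is thus at most $C_\kappa W(N)^{\kappa/4}$. Since $W(a)\le eW(N)^{1/2}$, the bound in (4) follows for all $N$ above a threshold independent of $B''$ and $d$. Below that threshold, use $j_n\le C^nD^n$ and choose $B''$ large. This proves the Proposition. ∎

## 3. Analysis of the critical behaviour

Define $K_c$ by $\bigcap I_n=[1-\eta,K_c]$, and put $\tau=K-K_c$. Let $p(K,h)$ be the pressure of (1). We call $(e,m)$ an *equilibrium value* if $(e,2m)$ is a subgradient of $p$. These are the bond averages of $\sigma_x\cdot\sigma_y$ and the staggered magnetizations of periodic Gibbs states.

**Theorem.** For every sufficiently large $d$ there are constants $c_0,c_1,c_2,c_4$ with the properties below, and $(K_c,c_1,c_2,c_4)\to(1,1,\frac34,1)$ as $d\to\infty$. Let $M(\tau,h)$ be the largest real root of
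$$c_2M^3-c_1\tau M=|h|.$$

(i) For $h=0$ and $0\le K\le K_c$, the Gibbs state is unique.

(ii) As $(\tau,h)\to0$ with $h\ne0$ and $\tau_+^{5/2}=o(|h|)$, every equilibrium value satisfies
$$m=M(\tau,h)\Big(\frac h{|h|}+o(1)\Big).$$
For small $\tau<0$, the susceptibility $\chi=\lim_{h\to0}m/h$ exists, and $\chi\sim1/(c_1|\tau|)$ as $\tau\uparrow0$.

(iii) For $h=0$ and $\tau\downarrow0$, the set of equilibrium magnetizations, divided by $M_0=(c_1\tau/c_2)^{1/2}$, converges to the regular hexagon spanned by the sixth roots of unity.

(iv) For $h=0$, every equilibrium value satisfies $e=e(K_c)+c_0\tau+(c_1c_4/c_2)\tau_++o(\tau)$.

Thus $\delta=3$ and $\gamma=1$ by (ii), and $\beta=1/2$ by (iii). By (iv), the energy has different finite one-sided derivatives at $K_c$, so $\alpha=0$.

**Proof of (i).** Let $K\in[1-\eta,K_c]$. Runs with $h=b=0$ are then admissible for all lengths. By the proof of Lemma 4, shortening a run of length $t$ to length $n$ changes a local expectation by an amount that is rapid in $n$. By (4), the initial means and the controls of the shortened run tend to zero as $t\to\infty$. Local expectations therefore forget the initial configuration. Gibbs states are invariant under the heat-bath dynamics, so there is only one.

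For $K<1-\eta$, the mean-field bound and concentration at fixed times give
$$j_n\le\Big(\prod_{t\le n}K(1+Ct^{-1/2})+o(1)\Big)D^n$$
for runs with $h=b=0$. For a large fixed $n$ this is at most $\frac12D^n$, which again gives uniqueness. ∎

**The limiting equation of state.** We have $|\lambda_n-\lambda_{n-1}|\le\varepsilon_n$ and $\lambda_n'=1+o(1)$. By (9), $\lambda_\infty(K_c)\le1$, and induction gives $K_c+\eta/(2n)\in I_n$. If $\lambda_\infty(K_c)<1$, a neighbourhood of $K_c$ would lie in every $I_n$. Hence $\lambda_\infty(K_c)=1$.

Evaluate the approximants on spatially constant trajectories $m+(-1)^iu$. Replace each $\Delta_n$ by its Taylor polynomial of degree five in $(m,u,h)$, sum over $n$, and add $\mathcal K_0$. This defines a function $\mathcal K_\infty$ which is $C^3$ in $K\le K_c$. Continue it past $K_c$ by the cubic Taylor polynomials in $K$ of the summed coefficients.

The equations $m+(-1)^tu=\mathcal K_\infty$, for the two parities of $t$, determine $u$ and $h$ by the implicit function theorem. The symmetries force the solution $h=H(m,K)$ to have the form
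$$H=\big(r(K)+c_2(K)|m|^2+c_2'(K)|m|^4\big)m-c_3(K)\bar m^5+O(|m|^7),\tag{15}$$
with real coefficients. Here $r(K)$ is a positive multiple of $1-\lambda_\infty(K)$, so $r=-c_1\tau+O(\tau^2)$. The same construction for the observable $z\cdot F_t(Kz+h)$, with $z=(D\sigma)_x$, gives the energy
$$e_0(K)+c_4(K)|m|^2+O(|m|^3).\tag{16}$$
Coefficients without an argument are evaluated at $K_c$, and $c_0=e_0'(K_c)$.

By Lemma 4, these coefficients tend to their mean-field values as $d\to\infty$. We compute those values directly; compare [15]. The relative entropy of a spin with mean $z$ is, through sixth order,
$$\mathcal I(z)=|z|^2-\tfrac13\mathrm{Re}\,z^3+\tfrac12|z|^4-\tfrac12|z|^2\mathrm{Re}\,z^3+\tfrac23|z|^6+\tfrac1{15}\mathrm{Re}\,z^6 .$$
The mean-field free energy of a pair of sites is
$$f=\mathcal I(u+m)+\mathcal I(u-m)-2K(|m|^2-|u|^2).$$
At $K=1$, minimization over $u$ gives $u=\bar m^2/4+O(|m|^4)$ and
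$$f=\tfrac34|m|^4+\tfrac7{12}|m|^6+\big(-\tfrac1{96}+\tfrac18-\tfrac14+\tfrac2{15}\big)\mathrm{Re}\,m^6+O(|m|^8).$$
The bracket equals $-1/480$. Since $H=\frac12\partial_{\bar m}f$ and $e=|m|^2-|u|^2$, we obtain
$$(c_1,c_2,c_3,c_4)\to\big(1,\tfrac34,\tfrac1{320},1\big).$$
From now on $d$ is fixed and constants may depend on it. The symbol $o(1)$ refers to the approach to the critical point.

**From runs to equilibrium.** Take a large $t$ with $\tau\le\eta/(2t)$ and $|h|\le\eta t^{-3/2}$. Put $\zeta=t^{-d/40}$, and choose an even $\ell\asymp t^{1/20}$. Tile a large torus $\Lambda$, of side divisible by $4\ell$, with closed cubic blocks of side $\ell$.

Assign to each block its two sublattice averages $m\pm u$ and its bond average $e$. Shared sites and bonds are divided equally among the blocks containing them. Partition the range of $(m,u,e)$ into $O(\zeta^{-5})$ *cells* of diameter $\zeta$.

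A cell is *relevant* if the event that all blocks lie in it has probability at least $\exp(-\zeta|\Lambda|)$. A pair of cells on two adjacent blocks is relevant if its repetition by reflections has at least that probability. Pass to a sequence of tori on which this classification is constant.

The model is reflection positive in planes through sites. The chessboard estimate [16] bounds the probability of events on distinct tiles by a product with one factor for each tile. That factor is the probability of the repeated event, raised to the power $1/(\text{number of tiles})$. All irrelevant cells and pairs together therefore have weight at most
$$\varrho=C\zeta^{-10}\exp(-\zeta\ell^d),$$
which is smaller than any power of $1/t$.

**Lemma 6.** A relevant cell satisfies $|m|\le Ct^{-1/2}$ and
$$h=H(m,K)+O(t^{-2.55}),\qquad e=e_0(K)+c_4(K)|m|^2+O(t^{-3/2}).\tag{17}$$
For $|K'-K|,|h'-h|\le1$, it also satisfies
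$$p(K',h')\ge p(K,h)+(K'-K)e+2(h'-h)\cdot m-C\zeta .\tag{18}$$
The magnetizations of a relevant pair differ by $O(\ell/t)$.

*Proof.* Restricting the partition function to the repeated event gives (18).

Condition the Gibbs measure on that event, and run the heat-bath dynamics for $t$ steps. The initial relative entropy is at most $\zeta|\Lambda|$. Its decrease in one step equals the relative entropy between the two successive laws.

Marton's inequality [17] states that a law with relative entropy $S$ with respect to a product law on $k$ sites can be coupled to it with at most $\sqrt{kS/2}$ disagreements on average. Apply it conditionally on the sublattice that is not updated. It shows that, up to time $t$, the block variables differ from the prescribed values by $O(t\sqrt\zeta)$ *in mean*, that is, after averaging over blocks and randomness.

Let $m_x(i)$ be the expected spin given the initial configuration, for $x$ of parity $i$. These are the means of an admissible run. By Jensen's inequality, their block averages obey the same estimate. The bounds on $|m|$, on $|u|$ and on relevant pairs now follow from (4).

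Put $\delta_x(i)=m_x(i)-m-(-1)^iu$. For $i\asymp t$, the variable $X$ of (13) satisfies
$$\|X(i)-DX(i-1)\|_\infty\le Ct^{-3/2}\log^2t,$$
by (14) and Lemma 5. For even $l\asymp t^{1/5}$, this and (11) give
$$\delta(i)=D^l\delta(i-l)+O(t^{-1.29}).$$

Let $\mathcal A$ replace a function by its block average on the given sublattice. The gradient bound for the random walk gives $\|(1-\mathcal A)D^l\|_{\infty\to\infty}\le C\ell/\sqrt l=O(t^{-1/20})$. Iterate
$$\delta(i)=\mathcal A\delta(i)+(1-\mathcal A)D^l\delta(i-l)+O(t^{-1.29})$$
thirty times. We obtain $|\delta_x(i)|\le Ct^{-1.29}+\xi_x(i)$, where $\xi\ge0$ is $O(t\sqrt\zeta)$ in mean.

Take $n=\lfloor t^{1/200}\rfloor$. At a given site, $\mathcal K_n$ depends on $O(n^{d+1})$ variables, and $n^{d+1}t\sqrt\zeta\le t^{-10}$. Hence the maximum of $|\delta|^2$ over those variables is $O(t^{-2.58})$ in mean.

For $i=t-1$ and $i=t$, expand $m(i)=\mathcal K_n+O(t^{-10})$ about the spatially constant trajectory, and average. The linear term is a convolution, so it contributes $O(t\sqrt\zeta)$. The remainder contributes $O(t^{-2.58})$. Replacing $\mathcal K_n$ by $\mathcal K_\infty$ costs $O(t^{-3})$. The implicit function theorem gives the first relation in (17). The same argument for the energy observable gives the second. ∎

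Where $p$ is differentiable, its gradient is the limit of the torus expectations. The equilibrium value then lies within $O(\zeta)$ of the convex hull of the relevant cells. Every subgradient is a convex combination of limits of such gradients. Convex constraints on relevant cells that hold near $(K,h)$ therefore pass to all equilibrium values.

**Proof of (ii).** Choose $t\asymp(\tau_++|h|^{2/3})^{-1}$, so that $t^{-5/2}=o(|h|)$. By (15) and (17), a relevant cell satisfies
$$h=\big[-c_1\tau(1+o(1))+c_2|m|^2(1+o(1))\big]m+o(|h|),$$
with a real bracket. Thus $m$ is nearly parallel or nearly antiparallel to $h$, and $|m|\ge|h|$. Since $p$ is even in $h$, (18) gives $m\cdot h\ge-C\zeta$. This excludes the antiparallel case, because $\zeta=o(|h|^2)$. Solving for $|m|$ proves the first assertion.

At fixed $\tau<0$, letting $h\to0$ in (17) gives $\chi=1/r(K)$. ∎

**Proof of (iv).** For $\tau\le0$ and $h=0$ we may let $t\to\infty$, so $e=e_0(K)$.

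Let $\tau>0$. Integrate the energy from $K_c$ to $K$ at the fixed field $h=\tau^{9/4}$, using (ii) and (17). Removing the field changes $p$ by at most $2|h|=o(\tau^2)$. Hence
$$p(K,0)=p(K_c,0)+\int_{K_c}^Ke_0(K')\,dK'+\frac{c_1c_4}{2c_2}\tau^2+o(\tau^2).\tag{19}$$
Convexity allows this expansion to be differentiated, which gives (iv). ∎

**Proof of (iii).** Take $t\asymp1/\tau$ and $|h|\le\tau^{5/2}$. Use (18) and (19) with $K'=K\pm\epsilon\tau$, and let $\epsilon\to0$ slowly. Every relevant cell then has $e=e_0(K)+c_4M_0^2+o(\tau)$. By (17), $|m|=M_0(1+o(1))$. Writing $\varphi=\arg m$, the tangential part of (17) is
$$|h|\sin(\arg h-\varphi)=c_3M_0^5\sin6\varphi+o(\tau^{5/2}).\tag{20}$$
For $|h|\le\tau^3$, the angle $\varphi$ is therefore within $o(1)$ of a multiple of $\pi/6$.

Suppose that an odd multiple occurs. By symmetry, some relevant $m^0$ at a field $|h^0|\le\tau^3$ has angle $\pi/6+o(1)$. Put $\psi=\pi/24$, and take a relevant $m$ at the field
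$$h=\epsilon\tau^{5/2}e^{i(\pi/6+\psi)},$$
where $\epsilon$ is small and fixed. Adding the two instances of (18) gives $(m-m^0)\cdot(h-h^0)\ge-C\zeta$. Hence $\theta=\arg m-\pi/6$ lies in $[-o(1),2\psi+o(1)]$. Equation (20) becomes
$$\epsilon\sin(\psi-\theta)+c_3(c_1/c_2)^{5/2}\sin6\theta=o(1).$$
For small $\epsilon$, the left side has a positive minimum on $[0,2\psi]$. This is a contradiction.

For $|h|\le\tau^3$, every relevant cell thus lies within $o(M_0)$ of a point $M_0e^{ik\pi/3}$. All equilibrium magnetizations at $h=0$ lie within $o(M_0)$ of the hexagon spanned by these points.

For the converse, set $h=0$. Call a bond between adjacent blocks *good* if both cells and their pair are relevant. Since $\ell/t=o(M_0)$, the nearest vertex of the hexagon is constant along good paths. By the chessboard estimate, $k$ given bonds are all bad with probability at most $(C\varrho^c)^k$. The Peierls argument then joins any two blocks by a good path with probability $1-O(\varrho^c)$, uniformly in $\Lambda$.

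It follows that the magnetization of the whole torus is within $o(M_0)$ of a vertex with probability $1-o(1)$. As $\Lambda$ grows, this magnetization concentrates on the set of equilibrium magnetizations. That set is convex and invariant under rotation by $\pi/3$, which proves (iii). ∎

## 4. Conclusion

For the nearest-neighbour three-state Potts antiferromagnet in every sufficiently large dimension, we have determined the four exponents studied in [4]. The approximants $\mathcal K_n$ converge together with their derivatives, so no scaling or universality hypothesis is needed. The rotational symmetry seen in the approximants of [4] becomes an exact property of the critical equation of state.

The restriction on $d$ is essential to the proof. Convergence requires the return probability of the random walk to dominate the growth of the response. We have not computed the smallest permitted dimension, and the three-dimensional problem remains open.

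The theorem also answers, for large $d$ and near $K_c$, the question about the ordered phase left open in [4]. The anisotropy $c_3\approx1/320$ is small and does not affect the four exponents, but its sign fixes the direction of ordering. The sixth roots of unity are the BSS directions: one sublattice favours one Potts state, and the other favours the remaining two equally. A rotationally symmetric phase would give a disc in part (iii), and the permutationally symmetric sublattice phase of [6] would give the hexagon rotated by $\pi/6$. Both are excluded just below the critical temperature.
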